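\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ii}{\mathrm{i}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{hyp}[thm]{Hypothesis}
\newtheorem{rem}[thm]{Remark}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Sine kernel universality for words in Haar unitary matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We determine the local eigenvalue statistics of every nontrivial word in independent Haar unitary matrices. If the word is not a proper power, the limit at each point of the circle is the sine process, and a central limit theorem holds at all mesoscopic scales. Words that are not conjugate, up to inversion, give independent sine processes. The proof uses the loop equations at all orders, first for traces of very long words and then for resolvents.
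\end{abstract}

\section{Introduction}

Let $U_1,\dots,U_r$ be independent Haar distributed matrices in $U(N)$, and let $w$ be a nontrivial element of the free group $\F$ on $r$ generators. Substituting the matrices for the generators gives a random unitary matrix $U_w$, for instance
\[
U_w=U_1U_2^{2}U_1^{-1}U_2^{-3}.
\]
Its law is called the word measure of $w$. When $w$ belongs to a basis of $\F$, this is the circular unitary ensemble (CUE). A few other words, such as products of commutators, have explicit character expansions. For a general word no usable formula for the eigenvalue density is known, and no independent factor can be split off.

Word measures are well understood at the macroscopic scale. The empirical spectral measure of $U_w$ becomes uniform \cite{Vo}. If $w$ is not a proper power, the traces of the powers of $U_w$ have the same Gaussian limit as in the CUE \cite{MSS,Rad}. The $1/N$ expansion of their moments is described by surfaces \cite{MP}. Expansions for smooth test functions \cite{Pa,CGH} reach arcs of length $N^{-c}$, with $c$ small, and \cite{AGL} gives small ball and Fourier estimates. These results leave open whether the agreement with the CUE persists down to the eigenvalue spacing. In this article we show that it does: if $w$ is not a proper power, $e^{\ii\theta_j}$ are the eigenvalues of $U_w$ and $E$ is fixed, then the points
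\[
\tfrac N2(\theta_j-E)
\]
converge to the sine process. The limit for proper powers follows from the joint version of this statement.

The corresponding results for a single Haar matrix are due to Dyson \cite{Dy} at the microscopic scale, to Soshnikov \cite{So} at mesoscopic scales, and to Rains \cite{Rai} for powers. Among models built from several matrices, bulk universality is known for sums of unitarily invariant matrices \cite{CL} and, very recently, for noncomposite polynomials of Wigner matrices \cite{PW}. We know of no earlier result on the local statistics of general word measures.

We follow the idea of Bekerman and Lodhia \cite{BL}, who read the loop equations of all orders as a recursion for moments and control its error terms by rigidity. For a word, the loop equations are those of the CUE, plus one error term for each repeated letter. The main difficulty is that no rigidity estimate is available to control these terms. We obtain the missing input from the loop equations for traces of words, by pushing them to lengths beyond $\sqrt N$. The iteration of such equations goes back to Hastings \cite{Ha}; see also \cite{GN}. Our local law uses the moment method of Bourgade, Mody and Pain \cite{BMP}. The use of eigenvector overlaps to decouple spectra is familiar from Cipolloni, Erd\H{o}s and Schr\"oder \cite{CES}. The limit is identified by a theorem of Bourgade and Huang \cite{BH}.

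The rest of Section 1 gives the background and the statements. Section 2 contains the proofs.

\subsection{Definitions and Background}

A letter is a generator of $\F$ or its inverse. We identify $v\in\F$ with its reduced word, of length $|v|$, and write $v\sim v'$ for conjugacy. For $v\ne1$, let $d(v)$ be the largest $d$ such that $v$ is a $d$-th power. We call $v$ a \emph{non-power} if $v\neq1$ and $d(v)=1$. We use three classical facts.

\begin{itemize}
\item[(F1)] Two elements of $\F$ are either powers of a common element or a free basis of the subgroup they generate. No nontrivial element is conjugate to its inverse.
\item[(F2)] If $x^jy^k=z^d$ with $|j|,|k|,d\ge2$, then $x$ and $y$ commute \cite{LS}.
\item[(F3)] If $H\subset\F$ is a finitely generated subgroup, each conjugacy class of $\F$ contains at most $C(H)$ conjugacy classes of $H$.
\end{itemize}
To see (F3), represent the nontrivial classes of $H$ by cyclically reduced closed paths in its finite Stallings graph \cite{St}. A path with a given label is determined by its starting vertex.

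For $E\in\R$, the local eigenvalue process of $w$ at $E$ is
\[
\mu_N^{w,E}=\sum_{j=1}^N\sum_{k\in\mathbb Z}\delta_{\frac N2(\theta_j-E+2\pi k)} .
\]
The \emph{sine process} is the determinantal point process with kernel $\frac{\sin(x-y)}{\pi(x-y)}$.

A holomorphic function $s$ on the upper half-plane with $\Im s\ge0$ has a representation
\[
s(\omega)=b+c\,\omega+\int\Big(\frac1{x-\omega}-\frac{x}{1+x^2}\Big)d\mu(x).
\]
It is \emph{particle-generated} if $\mu$ is a locally finite sum of unit point masses. We extend it by $s(\bar\omega)=\overline{s(\omega)}$. The following is the case $\beta=2$ of the bulk convergence criterion in \cite[Section 1.1]{BH}.

\begin{thm}[Bourgade--Huang]\label{BH}
Let $s_N$ be random particle-generated functions, with measures $\mu_N$, such that each $s_N(\omega)$ has finite moments of all orders. Suppose that for every $k\ge1$, uniformly for $\omega_1,\dots,\omega_k$ in compact subsets of $\C\setminus\R$,
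\begin{multline}\label{BHeq}
\E\Big[\big(s_N(\omega_1)^2+1\big)\prod_{j=2}^ks_N(\omega_j)\Big]\\
+\sum_{j=2}^k\E\Big[\partial_{\omega_j}\frac{s_N(\omega_1)-s_N(\omega_j)}{\omega_1-\omega_j}\prod_{l\ne1,j}s_N(\omega_l)\Big]\longrightarrow0 .
\end{multline}
Then $\mu_N$ converges in distribution, for the vague topology, to the sine process.
\end{thm}

\subsection{Results}

\begin{hyp}\label{hyp}
The pairs $(w_1,E_1),\dots,(w_n,E_n)\in\F\times\R$ are fixed, and:
\begin{itemize}
\item each $w_l$ is a non-power;
\item for $l\ne l'$, either $w_l\not\sim w_{l'}^{\pm1}$, or $w_l=w_{l'}$ and $E_l\not\equiv E_{l'}$ modulo $2\pi$.
\end{itemize}
\end{hyp}

\begin{rem}
The second condition only removes exact repetitions. Conjugate words have the same spectrum, and inverting a word reflects its spectrum.
\end{rem}

\begin{thm}\label{main}
Under Hypothesis \ref{hyp}, the processes $\mu_N^{w_1,E_1},\dots,\mu_N^{w_n,E_n}$ converge jointly in distribution to $n$ independent sine processes. The joint moments of their integrals against continuous compactly supported functions converge as well.
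\end{thm}

Every nontrivial word can be written $w=v^d$ with $v$ a non-power. Then $\mu_N^{w,E}$ is the dilation by $d$ of $\sum_{k=0}^{d-1}\mu_N^{v,(E+2\pi k)/d}$. So Theorem \ref{main} covers all words.

\begin{cor}
For every $w\ne1$ and every $E$, the process $\mu_N^{w,E}$ converges to the union of $d(w)$ independent sine processes, each dilated by the factor $d(w)$.
\end{cor}

Between the two scales we have the following.

\begin{thm}\label{clt}
Let $w$ be a non-power, $E\in\R$, and $f\in C^2(\R)$ real with compact support. Let $\eta=\eta_N\to0$ with $N\eta\to\infty$, and take the angles $\theta_j$ in $(E-\pi,E+\pi]$. Then
\[
\sum_{j=1}^Nf\Big(\frac{\theta_j-E}{\eta}\Big)-\frac{N\eta}{2\pi}\int f(x)\,dx
\]
converges in moments to a centered Gaussian variable with variance
\[
\sigma_f^2=\frac1{4\pi^2}\iint\Big(\frac{f(x)-f(y)}{x-y}\Big)^2dx\,dy .
\]
\end{thm}

The proofs rest on two estimates of independent interest. Proposition \ref{overlap} says that the eigenvectors of two non-commuting words have polynomially small overlaps. Proposition \ref{local} is an optimal local law for $U_w$.

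\section{Proof of Theorems \ref{main} and \ref{clt}}

Write $T_v=\Tr U_v$, $\tr=N^{-1}\Tr$ and $\|X\|_p=(\E|X|^p)^{1/p}$, where $p$ is always a positive integer. Constants $C$ may depend on $p$ and on the fixed words, and $N$ is large. Conjugation does not change spectra, so we take the words in the two theorems to be cyclically reduced. We set
\begin{equation}\label{K}
K=\lfloor N^{13/25}\rfloor .
\end{equation}

For $\zeta\in\C\setminus\R$ let
\[
g_\zeta(\theta)=\cot\frac{\theta-\zeta}2,\qquad
G_w(\zeta)=\ii\,\frac{U_w+e^{\ii\zeta}}{U_w-e^{\ii\zeta}},\qquad
m_w(\zeta)=\tr G_w(\zeta).
\]
The eigenvalues of $G_w(\zeta)$ are the $g_\zeta(\theta_j)$. We have $m_w(\bar\zeta)=\overline{m_w(\zeta)}$, and $\Im m_w>0$ on the upper half-plane. Moreover
\begin{equation}\label{ward}
|g_\zeta^2+1|=\frac{2\Im g_\zeta}{\sinh\Im\zeta}.
\end{equation}

\subsection{Loop Equations}

Fix a letter $a$ and a cyclically reduced word $v$. Each occurrence of $a^{\pm1}$ in $v$ defines a prefix $u$ of $v$ and a sign $\epsilon_u$:
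\begin{itemize}
\item for an occurrence of $a$, the prefix ends just before it, and $\epsilon_u=1$;
\item for an occurrence of $a^{-1}$, the prefix ends with it, and $\epsilon_u=-1$.
\end{itemize}
Let $P_a(v)$ be the set of these prefixes. Since $v$ is cyclically reduced, their lengths are distinct modulo $|v|$. If $v$ starts with $a$, then $1\in P_a(v)$, and every other $u\in P_a(v)$ satisfies $0<|u|<|v|$.

Below, $\Phi$ is a smooth function of finitely many complex variables. Complex conjugates count as separate variables, in agreement with $\overline{T_v}=T_{v^{-1}}$ and $\overline{m_w(\zeta)}=m_w(\bar\zeta)$. We write $\partial_l$ for the Wirtinger derivative in the $l$-th variable.

\begin{prop}\label{loop}
Let all words be cyclically reduced.

(a) If $v$ starts with $a$ and $\Phi$ is a function of the $T_{v_l}$, then
\begin{multline}\label{loopT}
\E[T_v\Phi]=-\frac1N\sum_{u\in P_a(v)\setminus\{1\}}\epsilon_u\,\E[T_uT_{u^{-1}v}\Phi]\\
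-\frac1N\sum_l\sum_{u\in P_a(v_l)}\epsilon_u\,\E[T_{vu^{-1}v_lu}\,\partial_l\Phi].
\end{multline}

(b) If $w$ starts with $a$ and $\Phi$ is a function of the $m_{w_l}(\zeta_l)$, then
\begin{equation}\label{loopG}
\E\big[(m_w(\zeta)^2+1+A)\Phi\big]+\frac1{N^2}\sum_l\E\big[(\mathbf 1_{w_l=w}\,S_l+B_l)\,\partial_l\Phi\big]=0 .
\end{equation}
Here, with $G=G_w(\zeta)$ and $G_l=G_{w_l}(\zeta_l)$,
\begin{align}
S_l&=\tr\big(G(G_l^2+1)\big)=2\,\partial_{\zeta_l}\Big[\cot\Big(\frac{\zeta_l-\zeta}2\Big)\big(m_w(\zeta_l)-m_w(\zeta)\big)\Big]\quad(w_l=w),\label{S}\\
A&=\sum_{u\in P_a(w)\setminus\{1\}}\epsilon_u\tr\big((G-\ii)U_u\big)\tr\big(U_u^{-1}(G+\ii)\big),\notag\\
B_l&=\sum_{u\in P_a(w_l)}\epsilon_u\tr\big(GU_u^{-1}(G_l^2+1)U_u\big),\notag
\end{align}
and the term $u=1$ is omitted from $B_l$ when $w_l=w$.
\end{prop}

\begin{proof}
For $X$ anti-Hermitian, let $D_X$ be the derivative at $t=0$ along $U_a\mapsto e^{tX}U_a$. Extend it complex-linearly to all matrices $X$. By invariance of the Haar measure, $D_X$ of any smooth function has mean zero. Hence, for a matrix-valued function $M$ and the matrix units $e_{jk}$,
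\begin{equation}\label{ibp}
\sum_{j,k}\E\big[D_{e_{jk}}(M_{jk}\Phi)\big]=0 .
\end{equation}
A term $M_1XM_2$ of $D_XM$ contributes $\Tr M_1\Tr M_2\,\Phi$ to this sum. A term $\Tr(XM_3)$ of $D_X\Phi$ contributes $\Tr(MM_3)$. The Leibniz and resolvent identities give
\begin{align*}
D_XU_v&=\sum_{u\in P_a(v)}\epsilon_uU_uXU_u^{-1}U_v,\\
D_XG&=\frac{\ii}2\sum_{u\in P_a(w)}\epsilon_u(G-\ii)U_uXU_u^{-1}(G+\ii).
\end{align*}
Taking $M=U_v$ in \eqref{ibp} yields (a), and taking $M=G$ yields (b). The second expression in \eqref{S} follows from $g_{\zeta'}^2+1=2\partial_{\zeta'}g_{\zeta'}$ and
\[
g_\zeta g_{\zeta'}=-1+\cot\Big(\frac{\zeta'-\zeta}2\Big)(g_{\zeta'}-g_\zeta).\qedhere
\]
\end{proof}

We call the terms in the two lines of \eqref{loopT} \emph{splittings} and \emph{mergers}. Neither increases the total length of the words, because $u^{-1}v_lu$ is a cyclic rotation of $v_l$. A splitting never produces the trivial word. A merger does so only if $v_l\sim v^{-1}$, and then for at most $d(v)$ prefixes $u$.

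If $w$ is a single letter, $A$ and the corresponding $B_l$ vanish, and \eqref{loopG} is the loop equation of the CUE. Our aim is to show that these terms are negligible in general.

\subsection{Control of the traces of long words}

We begin with a bound that holds for all words of length up to order $N^{2/3}$.

\begin{lem}\label{crude}
Let $v_1,\dots,v_k$ be nontrivial words with $\sum_l|v_l|\le n$, where $n^{3/2}\le N/8$. Then
\[
\Big|\E\prod_{l=1}^kT_{v_l}\Big|\le(2\sqrt n)^k .
\]
In particular, $\|T_v\|_p\le C|v|^{1/2}$ whenever $1\le|v|\le N^{3/5}$.
\end{lem}

\begin{proof}
Put $\lambda=2\sqrt n$. Let $M$ be the maximum of $\lambda^{-k}|\E\prod_l T_{v_l}|$ over the finite set of such families. We include the empty family, for which the value is $1$.

Given a nonempty family, reduce its words cyclically and apply \eqref{loopT} with $v=v_1$ and $\Phi=\prod_{l\ge2}T_{v_l}$. There are at most $n$ splittings, each leaving $k+1$ nontrivial words. There are at most $n$ mergers. Each leaves either $k-1$ nontrivial words, or $k-2$ nontrivial words and a factor $T_1=N$. Thus
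\[
\lambda^{-k}\Big|\E\prod_lT_{v_l}\Big|\le M\Big(\frac{n\lambda}N+\frac n{N\lambda}+\frac n{\lambda^2}\Big)\le\frac34M .
\]
So the maximum is attained at the empty family, and $M=1$. For the last claim, take $p$ copies each of $v$ and $v^{-1}$.
\end{proof}

A trace can be as large as $|v|^{1/2}$ when $v$ is a high power. To improve the bound for other words, we show that few splittings produce two high powers.

\begin{lem}\label{comb}
Let $v$ be a cyclically reduced non-power of length $n$, and let $D^2\ge2n$. At most $7(n/D)^2$ nontrivial proper prefixes $u$ of $v$ satisfy both $d(u)\ge D$ and $d(u^{-1}v)\ge D$.
\end{lem}

\begin{proof}
We may assume $n\ge D$. A subword of $v$ that is a $d$-th power in $\F$, with $d\ge D$, reads $yz^dy^{-1}$ without cancellation. Here $z$ is cyclically reduced, of length $q\le n/D\le D/2$.

Suppose first that $u$ has this form with $y$ nonempty, and let $c$ be the last letter of $y$. The block $z^d$ is preceded by $c$ and followed by $c^{-1}$. Since the word is reduced, $z$ neither ends with $c$ nor starts with $c^{-1}$. So the block is a maximal $q$-periodic segment of $v$, of length at least $D$. Two distinct such segments overlap in fewer than $q$ letters, so their starting points are more than $D/2$ apart. There are therefore at most $3n/D$ of them for each $q$. The position of the block determines $|y|$, and hence $u$. This case accounts for at most $3(n/D)^2$ prefixes. The same count applies when the suffix $u^{-1}v$ has this form with $y$ nonempty.

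In the remaining case, $u=z^d$ and $u^{-1}v=z'^{\,e}$, where $z$ is the prefix of $v$ of some length $q\le n/D$ and $z'$ is its suffix of some length $q'\le n/D$. Suppose two different prefixes give the same pair $(q,q')$. The segment of $v$ between their ends is then a positive power of both $z$ and $z'$. Hence $z$ and $z'$ are positive powers of one word, and $v=z^dz'^{\,e}$ is a proper power. This is excluded, so there are at most $(n/D)^2$ further prefixes.
\end{proof}

\begin{lem}\label{comb2}
Fix $C_0$. Let $Z=\sum_\alpha c_\alpha T_{v_\alpha}$ be a finite sum, where the $v_\alpha$ are non-powers, $|v_\alpha|\le C_0K$ and $\sum_\alpha|c_\alpha|\le C_0$. Then
\[
\|Z\|_{2p}\le C\,\frac{K^{11/6}}N+C\Big(\frac{K^{3/2}}N+\sum_{v_\alpha\sim v_\gamma^{\pm1}}|c_\alpha c_\gamma|\Big)^{1/2}.
\]
\end{lem}

\begin{proof}
We may assume the words are cyclically reduced. For the moment, allow them to be arbitrary nontrivial words, and set
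\[
\sigma(v)=\frac1N\sum_{u}\|T_u\|_{4p}\,\|T_{u^{-1}v}\|_{4p},
\]
where $u$ runs over the nontrivial proper prefixes of $v$.

Apply \eqref{loopT} to each $v_\alpha$ with $\Phi=Z^{p-1}\bar Z^p$, multiply by $c_\alpha$ and sum. Two words have at most $C_0K$ mergers. A nontrivial merged word has a trace of $L^p$ norm at most $C\sqrt K$, by Lemma \ref{crude}. H\"older's inequality therefore gives
\begin{multline*}
\|Z\|_{2p}^{2p}\le C\|Z\|_{2p}^{2p-1}\max_\alpha\sigma(v_\alpha)\\
+C\|Z\|_{2p}^{2p-2}\Big(\frac{K^{3/2}}N+\sum_{v_\alpha\sim v_\gamma^{\pm1}}|c_\alpha c_\gamma|\,d(v_\alpha)\Big),
\end{multline*}
and so
\begin{equation}\label{holder}
\|Z\|_{2p}\le C\max_\alpha\sigma(v_\alpha)+C\Big(\frac{K^{3/2}}N+\sum_{v_\alpha\sim v_\gamma^{\pm1}}|c_\alpha c_\gamma|\,d(v_\alpha)\Big)^{1/2}.
\end{equation}

Lemma \ref{crude} shows that $\sigma(v)\le CK^2/N\le CK^{1/3}$. Applying \eqref{holder} to a single word, we get for every $p$
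\begin{equation}\label{single}
\|T_v\|_{2p}\le C\big(K^{1/3}+d(v)^{1/2}\big),\qquad 1\le|v|\le C_0K .
\end{equation}

Now let $v$ be a cyclically reduced non-power, and use Lemma \ref{comb} with $D=K^{2/3}$. There are at most $CK^{2/3}$ exceptional prefixes, and each contributes at most $CK/N$ to $\sigma(v)$. For every other prefix, one of the two factors is at most $CK^{1/3}$ by \eqref{single}, and the other is at most $CK^{1/2}$. Hence
\[
\sigma(v)\le \frac CN\big(K^{5/3}+K^{11/6}\big).
\]
Inserting this in \eqref{holder} proves the lemma.
\end{proof}

We can now prove the main estimate. Let $\Pi^x_I$ be the spectral projection of $U_x$ on an arc $I$ of length $|I|$.

\begin{prop}\label{overlap}
Let $x,y\in\F$ be fixed and non-commuting. For all arcs $I,J$,
\[
\big\|\Tr\big(\Pi_I^x\Pi_J^y\big)\big\|_p\le CN\Big(|I|+\frac1K\Big)\Big(|J|+\frac1K\Big).
\]
\end{prop}

\begin{proof}
The trace is additive in $I$ and in $J$, so we may assume $|I|,|J|\le1/K$. A translate of the Fej\'er kernel, multiplied by $C/K$, is a trigonometric polynomial
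\[
\sum_{|j|<K}b_je^{\ii j\theta}\ge\mathbf 1_I(\theta),\qquad |b_j|\le C/K .
\]
Choose $b'_k$ in the same way for $J$. The trace of a product of two nonnegative matrices is monotone in each of them, so
\[
0\le\Tr\big(\Pi_I^x\Pi_J^y\big)\le\sum_{|j|,|k|<K}b_jb'_k\,T_{x^jy^k}.
\]
By (F1), $x$ and $y$ form a free basis of $H=\langle x,y\rangle$. In particular $x^jy^k\ne1$ unless $j=k=0$, and that term is at most $CN/K^2$.

There are $O(K)$ other terms with $|j|\le1$ or $|k|\le1$. By Lemma \ref{crude}, their sum has $L^p$ norm at most $CK^{-1/2}$.

The remaining words are non-powers by (F2). They are pairwise non-conjugate in $H$. By (F3), each conjugacy class of $\F$ contains a bounded number of them. Lemma \ref{comb2} thus bounds the $L^p$ norm of their sum by
\[
C\frac{K^{11/6}}N+C\Big(\frac{K^{3/2}}N+\frac1{K^2}\Big)^{1/2}\le C\big(N^{-7/150}+N^{-11/100}\big).
\]
All these contributions are $O(N^{-1/25})=O(N/K^2)$, as required.
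\end{proof}

The point of taking $K\gg\sqrt N$ is that $N/K^2\to0$. The squared overlaps between the eigenvectors of two short arcs then have a small sum, however short the arcs are.

\subsection{Control of the linear statistics}

In this subsection $w$ is a cyclically reduced non-power and $m=m_w$. Each $w_l$ is either equal to $w$, or a cyclically reduced non-power with $w_l\not\sim w^{\pm1}$.

For every prefix $u$ occurring in $A$, the elements $w$ and $uwu^{-1}$ do not commute. For every $u$ occurring in $B_l$, neither do $w$ and $u^{-1}w_lu$. Indeed, by (F1), two commuting non-powers are equal or inverse to each other. This settles the case $w_l\ne w$. Otherwise (F1) would force $u$ to commute with $w$, and so to be a power of $w$. That is impossible, since $0<|u|<|w|$ and $w$ is cyclically reduced.

Proposition \ref{overlap} therefore applies to all the error terms. Put
\[
M_p=1+\sup\big\{\|m(\zeta)\|_p:\ 1/N\le\Im\zeta\le1\big\},
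\]
which is finite for each $N$.

\begin{lem}\label{errors}
Fix $\varepsilon\in(0,1)$. Let $\eta=|\Im\zeta|\in[\varepsilon/N,1]$ and $\varepsilon\eta\le|\Im\zeta_l|\le\min(1,\eta/\varepsilon)$. With $C$ depending also on $\varepsilon$,
\[
N\eta\,\|A\|_p\le CM_{2p}N^{-1/200},\qquad
\eta^2\|B_l\|_p\le C\big(\eta^{1/2}+N^{-1/25}\big).
\]
\end{lem}

\begin{proof}
Let $\rho$ run over the numbers $2^k\max(\eta,1/N)\le2\pi$, $k\ge0$. Let $I_\rho$ and $J_\rho$ be the arcs of points within distance $\rho$ of $\Re\zeta$ and of $\Re\zeta_l$. Then
\begin{equation}\label{dyadic}
|g_\zeta|+1\le C\sum_\rho\rho^{-1}\mathbf 1_{I_\rho},\qquad
|g_{\zeta_l}^2+1|\le C\sum_\rho\rho^{-2}\mathbf 1_{J_\rho}.
\end{equation}

We start with $B_l$. Expanding in the eigenbases of $U_w$ and $U_{u^{-1}w_lu}$ gives
\[
\big|\tr\big(GU_u^{-1}(G_l^2+1)U_u\big)\big|\le\frac CN\sum_{\rho,\rho'}\frac{\Tr\big(\Pi^w_{I_\rho}\Pi_{J_{\rho'}}^{u^{-1}w_lu}\big)}{\rho\,\rho'^2}.
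\]
By Proposition \ref{overlap},
\[
\eta^2\|B_l\|_p\le C\Big(\log\frac2\eta+\frac1{K\eta}\Big)\Big(\eta+\frac1K\Big)\le C\big(\eta^{1/2}+N^{-1/25}\big).
\]

For $A$, we bound each of its two factors in $L^{2p}$. Suppose first that $\eta\le N^{-49/100}$. Let $\psi_j$ be an orthonormal eigenbasis of $U_w$. Let $I$ be an arc with center $x$ and half-length $\rho\in[1/N,1/K]$. It contains at most $CN\rho\,\Im m(x+\ii\rho)$ eigenvalues. Also
\[
\sum_{\theta_j\in I}|\langle\psi_j,U_u\psi_j\rangle|^2\le\Tr\big(\Pi_I^w\Pi_I^{uwu^{-1}}\big).
\]
The Cauchy--Schwarz inequality and Proposition \ref{overlap} give
\[
\frac1{N\rho}\Big\|\sum_{\theta_j\in I}|\langle\psi_j,U_u\psi_j\rangle|\Big\|_{2p}\le C\Big(\frac{M_{2p}}{K^2\rho}\Big)^{1/2}.
\]
For $\rho>1/K$, we cover $I$ by $O(K\rho)$ arcs of half-length $1/K$, and obtain the bound $C(M_{2p}/K)^{1/2}$ instead. By \eqref{dyadic}, each factor in $A$ has $L^{2p}$ norm at most
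\[
CM_{2p}^{1/2}\big((K^2\eta)^{-1/2}+K^{-1/2}\log N\big).
\]
Consequently
\[
N\eta\|A\|_p\le CM_{2p}\Big(\frac N{K^2}+\frac{N\eta\log^2N}K\Big)\le CM_{2p}N^{-1/200}.
\]

Suppose now that $\eta>N^{-49/100}$. If $\Im\zeta>0$, then
\[
G-\ii=2\ii\sum_{k\ge1}e^{\ii k\zeta}U_w^{-k},\qquad G+\ii=2\ii\sum_{k\ge0}e^{\ii k\zeta}U_w^{-k}.
\]
The case $\Im\zeta<0$ follows by taking adjoints. All the words $w^{k}u^{\pm1}$, $k\in\mathbb Z$, are nontrivial. We use Lemma \ref{crude} for $k\le\sqrt N$. For larger $k$ we use $|T_v|\le N$, and these terms are smaller than any power of $N$. Each factor in $A$ thus has $L^{2p}$ norm at most $C\eta^{-3/2}/N$. Hence $N\eta\|A\|_p\le C/(N\eta^2)\le CN^{-1/50}$.
\end{proof}

\begin{prop}\label{local}
For every non-power $w$, uniformly for $0<\Im\zeta\le1$,
\[
\|m_w(\zeta)-\ii\|_p\le\frac{C}{N\Im\zeta}.
\]
\end{prop}

\begin{proof}
Let $\eta=\Im\zeta\in[1/N,1]$ and $Q=m(\zeta)^2+1$. We apply \eqref{loopG} with $\Phi=Q^{p-1}\bar Q^p$, which is a polynomial in $m(\zeta)$ and $m(\bar\zeta)$. We have $|\partial_l\Phi|\le C|m(\zeta)||Q|^{2p-2}$. By \eqref{ward} and $|g_\zeta|\le C/\eta$, we also have $|S_l|\le C|m(\zeta)|/\eta^2$. H\"older's inequality and Lemma \ref{errors} give
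\[
\|Q\|_{2p}^2\le\frac{CM_{4p}}{N\eta}\|Q\|_{2p}+\frac{CM_{4p}^2}{(N\eta)^2},
\qquad\text{so}\qquad
\|Q\|_{2p}\le\frac{CM_{4p}}{N\eta}.
\]
Therefore $\|m(\zeta)\|_{4p}^2\le1+CM_{4p}$. Taking the supremum over $\zeta$ shows that $M_{4p}\le C$. Since $|m(\zeta)+\ii|\ge1$, we have $|m(\zeta)-\ii|\le|Q|$. This proves the claim for $\eta\ge1/N$.

For $\eta<1/N$, the Schwarz--Pick inequality $|m'|\le\Im m/\eta$ implies
\[
|m(x+\ii\eta)|\le(N\eta)^{-1}|m(x+\ii/N)|,
\]
and the claim follows from the case $\eta=1/N$.
\end{proof}

From now on, the factor $M_{2p}$ in Lemma \ref{errors} can be dropped.

\subsection{Proof of Theorem \ref{main}}

Set $s_l(\omega)=m_{w_l}(E_l+2\omega/N)$. By the partial fraction expansion of the cotangent, $s_l$ is particle-generated, with measure $\mu_N^{w_l,E_l}$. Proposition \ref{local} bounds all moments of $s_l(\omega)$, uniformly in $N$ and on compact subsets of $\C\setminus\R$. Cauchy's formula gives the same for its derivatives.

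Let $\Psi$ be a smooth function, with values in $[1,2]$ and bounded derivatives, of finitely many values of $s_2,\dots,s_n$. We apply \eqref{loopG} with
\[
w=w_1,\qquad\zeta=E_1+\frac{2\omega_1}N,\qquad\Phi=\Psi\prod_{j=2}^ks_1(\omega_j).
\]
All imaginary parts are of order $1/N$. By Lemma \ref{errors}, $A$ and every $N^{-2}B_l$ tend to $0$ in each $L^p$.

It remains to evaluate the terms \eqref{S}. For a variable $s_1(\omega_j)$, the function $\cot x-1/x$ is analytic and vanishes at $0$, so in $L^p$
\[
\frac{S_j}{N^2}=\partial_{\omega_j}\frac{s_1(\omega_1)-s_1(\omega_j)}{\omega_1-\omega_j}+O(N^{-2}).
\]
A variable of $\Psi$ produces a term \eqref{S} only if it is a value of some $s_l$ with $w_l=w_1$. Then $E_l\not\equiv E_1$, so the cotangent in \eqref{S} and its derivative stay bounded. This term, divided by $N^2$, is $O(1/N)$ in $L^p$.

All these estimates are uniform on compact sets. Thus $s_1$ satisfies \eqref{BHeq} under the probability measure with density $\Psi/\E\Psi$. By Theorem \ref{BH}, for every bounded continuous function $F$ of a configuration,
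\begin{equation}\label{indep}
\E\big[F(\mu_N^{w_1,E_1})\Psi\big]-\E[F(\mathrm{Sine})]\,\E[\Psi]\longrightarrow0 ,
\end{equation}
where $\mathrm{Sine}$ denotes the sine process.

The functions $s_1,\dots,s_n$ are tight for locally uniform convergence on the upper half-plane, since $\Im s_l\ge0$ and $s_l(\ii)$ is tight. The representing measure depends continuously on the function, for the vague topology. By \eqref{indep}, in any subsequential limit the first measure is a sine process, independent of the other $n-1$ functions and hence of their measures. The same argument applies to each index. So the limit consists of $n$ independent sine processes.

Finally, $\mu_N^{w_l,E_l}([x-1,x+1])\le2\Im s_l(x+\ii)$ has bounded moments of all orders. This gives the convergence of moments. \qed

\subsection{Proof of Theorem \ref{clt}}

For $\omega\in\C\setminus\R$ set
\[
\Delta(\omega)=N\eta\,\big(m_w(E+\eta\omega)-\ii\sgn\Im\omega\big).
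\]
By Proposition \ref{local},
\begin{equation}\label{dom}
\|\Delta(\omega)\|_p\le C/|\Im\omega|\qquad\text{for }0<\eta|\Im\omega|\le1 .
\end{equation}

Fix distinct non-real $\omega_1,\dots,\omega_k$. Apply \eqref{loopG} with $\zeta=E+\eta\omega_1$ and $\Phi=\prod_{l\ge2}\Delta(\omega_l)$, and multiply it by $N\eta$. By Lemma \ref{errors}, $N\eta A$ and $\eta^2B_l$ tend to $0$ in every $L^p$. By \eqref{dom}, Cauchy's formula and \eqref{S}, we have in every $L^p$
\begin{align*}
N\eta\,\big(m_w(\zeta)^2+1\big)&=2\ii\,(\sgn\Im\omega_1)\,\Delta(\omega_1)+o(1),\\
\eta^2S_l&=4\ii\,\frac{\sgn\Im\omega_1-\sgn\Im\omega_l}{(\omega_1-\omega_l)^2}+o(1).
\end{align*}
Let $\Gamma(\omega,\omega')=-4(\omega-\omega')^{-2}$ if $\omega$ and $\omega'$ lie in opposite half-planes, and $\Gamma(\omega,\omega')=0$ otherwise. We obtain the recursion
\[
\E\prod_{l=1}^k\Delta(\omega_l)=\sum_{l=2}^k\Gamma(\omega_1,\omega_l)\,\E\prod_{j\ne1,l}\Delta(\omega_j)+o(1).
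\]
By induction on $k$, these moments converge to the sums over pairings given by Wick's formula with covariance $\Gamma$.

Let $\chi$ be a smooth function supported in $[-1,1]$ and equal to $1$ near $0$. Put $\tilde f(x+\ii y)=(f(x)+\ii yf'(x))\chi(y)$, so that $|\bar\partial\tilde f|\le C|y|$. For $|\eta t|\le\pi$, the difference between $\eta\cot(\eta(t-\omega)/2)$ and $2/(t-\omega)$ is holomorphic in $\omega$ near the support of $\tilde f$. The Cauchy--Pompeiu formula then gives
\[
f(t)=\frac1{2\pi}\int\bar\partial\tilde f(\omega)\,\eta\cot\frac{\eta(t-\omega)}2\,d^2\omega .
\]
The average of $g_\zeta$ over the circle is $\ii\sgn\Im\zeta$. Hence the centered linear statistic of the theorem equals
\[
\frac1{2\pi}\int\bar\partial\tilde f(\omega)\,\Delta(\omega)\,d^2\omega .
\]
By \eqref{dom} and dominated convergence, its moments converge to those of a centered Gaussian variable whose variance does not depend on $w$.

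To identify the variance, take $w$ to be a generator. Then $\E[T_{w^j}\overline{T_{w^k}}]=\delta_{jk}\min(|k|,N)$ for $j,k\ne0$ \cite{DE}. With $\hat f(\xi)=\int f(x)e^{-\ii\xi x}dx$, the variance of the statistic is therefore
\[
\frac{\eta^2}{4\pi^2}\sum_{k\in\mathbb Z}\min(|k|,N)\,|\hat f(\eta k)|^2\longrightarrow\frac1{4\pi^2}\int|\xi|\,|\hat f(\xi)|^2d\xi=\sigma_f^2 .
\]
This completes the proof. \qed

\begin{rem}
The exponent in \eqref{K} has not been optimized. We expect Proposition \ref{overlap} to hold with $K=N^{1-\varepsilon}$, but we do not prove this. The two theorems need only some exponent above $1/2$. The argument gives no rate of convergence in Theorem \ref{main}, because Theorem \ref{BH} is qualitative.
\end{rem}

\begin{thebibliography}{99}
\small

\bibitem{AGL} N. Avni, I. Glazer and M. Larsen. Fourier and small ball estimates for word maps on unitary groups. arXiv preprint, 2024.

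\bibitem{BL} F. Bekerman and A. Lodhia. Mesoscopic central limit theorem for general $\beta$-ensembles. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 54, 2018.

\bibitem{BH} P. Bourgade and J. Huang. Loop equations characterize random matrix statistics. arXiv:2607.07617, 2026.

\bibitem{BMP} P. Bourgade, K. Mody and M. Pain. Optimal local law and central limit theorem for $\beta$-ensembles. \emph{Comm. Math. Phys.} 390, 2022.

\bibitem{PW} \emph{Bulk universality for polynomials of Wigner matrices}. arXiv:2612.10014, 2026.

\bibitem{CL} Z. Che and B. Landon. Local spectral statistics of the addition of random matrices. \emph{Probab. Theory Related Fields} 175, 2019.

\bibitem{CGH} C.-F. Chen, J. Garza-Vargas and R. van Handel. A new approach to strong convergence II. The classical ensembles. arXiv preprint, 2024.

\bibitem{CES} G. Cipolloni, L. Erd\H{o}s and D. Schr\"oder. Quenched universality for deformed Wigner matrices. \emph{Probab. Theory Related Fields} 185, 2023.

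\bibitem{DE} P. Diaconis and S. N. Evans. Linear functionals of eigenvalues of random matrices. \emph{Trans. Amer. Math. Soc.} 353, 2001.

\bibitem{Dy} F. J. Dyson. Statistical theory of the energy levels of complex systems. III. \emph{J. Math. Phys.} 3, 1962.

\bibitem{GN} A. Guionnet and J. Novak. Asymptotics of unitary multimatrix models: the Schwinger--Dyson lattice and topological recursion. \emph{J. Funct. Anal.} 268, 2015.

\bibitem{Ha} M. B. Hastings. Random unitaries give quantum expanders. \emph{Phys. Rev. A} 76, 2007.

\bibitem{LS} R. C. Lyndon and M.-P. Sch\"utzenberger. The equation $a^M=b^Nc^P$ in a free group. \emph{Michigan Math. J.} 9, 1962.

\bibitem{MP} M. Magee and D. Puder. Matrix group integrals, surfaces, and mapping class groups I: $U(n)$. \emph{Invent. Math.} 218, 2019.

\bibitem{MSS} J. A. Mingo, P. \'Sniady and R. Speicher. Second order freeness and fluctuations of random matrices II. Unitary random matrices. \emph{Adv. Math.} 209, 2007.

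\bibitem{Pa} F. Parraud. Asymptotic expansion of smooth functions in deterministic and iid Haar unitary matrices, and application to tensor products of matrices. arXiv preprint, 2023.

\bibitem{Rad} F. R\u{a}dulescu. Combinatorial aspects of Connes's embedding conjecture and asymptotic distribution of traces of products of unitaries. In \emph{Operator Theory 20}, Theta, 2006.

\bibitem{Rai} E. M. Rains. Images of eigenvalue distributions under power maps. \emph{Probab. Theory Related Fields} 125, 2003.

\bibitem{So} A. Soshnikov. The central limit theorem for local linear statistics in classical compact groups and related combinatorial identities. \emph{Ann. Probab.} 28, 2000.

\bibitem{St} J. R. Stallings. Topology of finite graphs. \emph{Invent. Math.} 71, 1983.

\bibitem{Vo} D. Voiculescu. Limit laws for random matrices and free products. \emph{Invent. Math.} 104, 1991.

\end{thebibliography}

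\end{document}
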